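# Learning from Quantum Data in High Energy Physics at the Classical Sample Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical event can be used to score any number of models, whereas a quantum event is disturbed by the first measurement made on it. We prove that, for choosing a model, this costs only a constant factor in data. Any minimax loss built from $M$ observables can be minimized to accuracy $\varepsilon$, with failure probability $\delta$, using $O(\varepsilon^{-2}\log(M/\delta))$ events. The bound is independent of the dimension and is optimal. It covers the training of quantum classifiers and the selection of the best of $M$ simulated mixed states, for which the best previous dimension-free bound was $O(\varepsilon^{-2}\log M\log(M/\delta))$. We also lower the cost of estimating all $M$ expectation values from that same bound to $O(\varepsilon^{-2}(\log^2M+\log(1/\delta)))$. The measurements are collective, and no claim is made about their running time.

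## 1. Introduction

Analyses in high energy physics (HEP) compare many hypotheses with one dataset and require very small error probabilities. With classical data these two demands add: comparing $M$ models at confidence $1-\delta$ takes a number of events proportional to $\log M+\log(1/\delta)$.

The review by Guan et al. [1] surveyed the first uses of quantum machine learning in HEP. It found no established advantage on classical datasets and called for more theory. It also proposed applying trainable circuits directly to the quantum states produced by a sensor or a simulation, without estimating how much data this would take. Such events cannot be copied, and different circuit parameters define incompatible measurements, so the classical counting argument fails.

We show that the classical event count nevertheless suffices. The proof has two new ingredients. The first is a measurement that turns tests of individual models into a search over all of them, with constant overhead. The second makes the failure probability of a verifiable measurement exponentially small without repeating it on new data.

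Section 2 reviews earlier work and states the results. Sections 3 and 4 develop the two ingredients, and Section 5 combines them. Applications are given in Section 6, and limitations are discussed in Section 7.

## 2. Learning from Quantum Data

### 2.1 Models and losses

Events are independent copies of an unknown finite-dimensional state $\rho$, which may include a classical label. Each model $y$ comes with known Hermitian operators $O_{y,j}$ of norm at most one, and its loss is

$$L(y)=\max_j\operatorname{tr}(O_{y,j}\rho).$$

Let $M\ge2$ be the total number of operators. A classifier needs one operator per model, and a goodness-of-fit loss needs many. The related task of estimating $M$ expectation values simultaneously is called *shadow tomography* [2].

### 2.2 Earlier work

The bounds of [3, 4] for learning a measurement depend on the compatibility or the shadow norm of the class. Bădescu and O'Donnell [5] gave a threshold search with cost quadratic in $\log M$, and a dimension-free selection among $M$ states with cost cubic in $\log M$. Their approach was extended to risk minimization in [6].

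Chen, O'Donnell, Pelecanos and Wright [7] obtained shadow tomography in dimension $d$ from $O(\varepsilon^{-3}\log M\sqrt{\log d})$ copies. Applied to a single update, their analysis gives threshold search with $O(\varepsilon^{-2}\log M)$ copies. We therefore regard the case of one operator per model and constant $\delta$ as known.

The best dimension-free bound for shadow tomography is $O(\varepsilon^{-2}\log M\log(M/\delta))$. It is due to Jeronimo, Huang and Liu [8] and, independently, Grewal, Pelecanos, Spilecki, Tang and Wright [9]. Better bounds are known when $\varepsilon\lesssim1/d$ (see [9]). Li [10] achieves polynomial time with more copies.

### 2.3 Results

Throughout, $0<\varepsilon,\delta<1/2$ and logarithms are natural. The implied constants in both theorems are absolute.

**Theorem 1.** *There is a measurement on $O(\varepsilon^{-2}\log(M/\delta))$ copies that, for every $\rho$, returns with probability at least $1-\delta$ a model $y$ with $L(y)\le\min L+\varepsilon$.*

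**Theorem 2.** *For any $M$ observables of norm at most one, there is a measurement on $O(\varepsilon^{-2}(\log^2M+\log(1/\delta)))$ copies that, for every $\rho$, estimates all their expectation values within $\varepsilon$ with probability at least $1-\delta$.*

The table compares dimension-free bounds, omitting the common factor $\varepsilon^{-2}$.

| Task | Previous | This work |
|---|---|---|
| Selecting a classifier | $\log M\log(1/\delta)$, from [7] by repetition | $\log M+\log(1/\delta)$ |
| Selecting a mixed state, or any minimax loss | $\log M\log(M/\delta)$, from [8, 9] | $\log M+\log(1/\delta)$ |
| Shadow tomography | $\log M\log(M/\delta)$ [8, 9] | $\log^2M+\log(1/\delta)$ |

Theorem 1 is optimal. For $\varepsilon,\delta<1/64$, classical agnostic learning of a class of VC dimension $v$ needs $\Omega(\varepsilon^{-2}(v+\log(1/\delta)))$ samples [11]. Take all labellings of $v=\lfloor\log_2M\rfloor$ points and encode the samples as diagonal states. Any quantum measurement on these is a classical randomized algorithm, so the lower bound applies.

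Theorem 2 is optimal when $\log(1/\delta)\ge\log^2M$, because estimating the bias of one coin already takes $\Omega(\varepsilon^{-2}\log(1/\delta))$ samples.

## 3. Robust Measurements

### 3.1 Counting excitations

Group the copies into *sites* of $s$ copies each, with Hilbert space $\mathfrak h$. Let $\psi\in\mathfrak h\otimes\mathcal R$ purify $\rho^{\otimes s}$. Our measurements never act on $\mathcal R$ and never depend on $\psi$.

Following [7, 12], set $Q=1-|\psi\rangle\langle\psi|$. The operator $N_S=\sum_{i\in S}Q_i$ counts the *excitations* in a set $S$ of sites, and $N$ counts them on all sites. A unit vector on $n$ sites is *$c$-regular* if it is supported on $N\le cn$. Such vectors are the almost-product states of [13].

For $X\ge0$, let $\|X\|_c$ be the largest expectation of $X$ in a $c$-regular vector. This is the norm of a compression of $X$, so it is unchanged by adding auxiliary systems.

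An *effect* is an operator between $0$ and $1$. For $X\ge0$ and a projector $P$, we will often use

$$X\le2PXP+2(1-P)X(1-P).\tag{1}$$

**Lemma 3.** *Let $E$ be an effect and $P$ a projector with $PEP\le2^{-8}$. Measure $\{E,1-E\}$ on each of $m$ systems. On any state supported on $\sum_i(1-P)_i\le m/10$, the probability of at least $m/2$ outcomes $E$ is at most $e^{-m}$.*

*Proof.* By (1), $1+63E\le\frac32\,128^{1-P}$. By Markov's inequality, the effect describing the event is at most $8^{-m}(1+63E)^{\otimes m}$. Its expectation is therefore at most $(3/16)^m128^{m/10}\le e^{-m}$. ∎

### 3.2 Testing one model

The next lemma is a robust form of the quantum OR test [14].

**Lemma 4.** *Suppose $y$ has at most $M$ operators, each with spectrum in an interval of length 2. Fix a threshold $\theta$ and a gap $\Delta>0$. Let $s\ge80/\Delta^2$ and $m\ge4\log(2M)$. There is an effect $V_y$ on $m$ sites such that*

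$$L(y)\le\theta\ \Rightarrow\ \|1-V_y\|_{1/10}\le e^{-m/4},\qquad L(y)\ge\theta+\Delta\ \Rightarrow\ \|V_y\|_{1/10}\le e^{-m/4}.$$

*Proof.* Let $E_j$ project onto the event that the mean of $O_{y,j}$ within a site exceeds $\theta+\Delta/2$. By Hoeffding's inequality [15], $\langle E_j\rangle_\psi\le10^{-4}$ if $\operatorname{tr}(O_{y,j}\rho)\le\theta$. Likewise $\langle1-E_j\rangle_\psi\le10^{-4}$ if $\operatorname{tr}(O_{y,j}\rho)\ge\theta+\Delta$.

Let $F_j$ project onto the event that $E_j$ holds on at least $m/2$ sites, and put

$$V_y=\Big(1+e^{m/2}\sum_jF_j\Big)^{-1}.$$

In the first case, $1-V_y\le e^{m/2}\sum_jF_j$, and Lemma 3 gives the bound $Me^{-m/2}$. In the second, let $j$ attain $L(y)$. Inversion reverses the operator order, so $V_y\le1-F_j+e^{-m/2}$. Lemma 3 applied to $1-E_j$ gives the bound $2e^{-m/2}$. Both bounds are at most $e^{-m/4}$. ∎

### 3.3 Searching over models

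For $H>0$, the derivative of the matrix logarithm at $H$ is the positive map

$$\mathcal T_H(X)=\int_0^\infty(t+H)^{-1}X(t+H)^{-1}\,dt.$$

It satisfies $\mathcal T_H(H)=1$ and $\mathcal T_H(1)=H^{-1}$. Any decomposition of $H$ into positive terms therefore defines a measurement, as in the decoder of Beigi and Tomamichel [16]. We apply this to tests summed over all subsets of a random sample.

**Proposition 5.** *There are absolute constants $C_0,C_1$ with the following property. Given at most $M$ effects $V_y$ on $m\ge C_0\log(2M)$ sites, there is a measurement on $n=C_1m$ sites that returns an index or aborts. Call $y$ rejected if $\|V_y\|_{1/10}\le e^{-m/4}$. If some $y_*$ has $\|1-V_{y_*}\|_{1/10}\le e^{-m/4}$, then on every $10^{-6}$-regular input the probability of aborting or returning a rejected index is at most $10^{-3}$.*

*Proof.* Put $\alpha=10^{-4}$ and $c=10^{-6}$, and take $C_1\ge80$ even. Draw $k$ uniformly from $\{n/2+1,\dots,n\}$, and then a uniform set $T$ of $k$ sites. Below, $S$ ranges over the $m$-subsets of $T$, and $V_y^S$ denotes $V_y$ acting on $S$. Set

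$$H_T=\sum_S\Big(\alpha+\sum_yV_y^S\Big).$$

Outcome $y$ has effect $\mathcal T_{H_T}(\sum_SV_y^S)$, and aborting has effect $\alpha\binom kmH_T^{-1}$. Angle brackets denote expectations in the $c$-regular input $\varphi$.

*Aborting.* Let $V$ be the average of $V_{y_*}^S$ over $S$. The abort effect is at most $\alpha(\alpha+V)^{-1}\le\alpha+1-V$. By (1),

$$1-V_{y_*}^S\le2e^{-m/4}+20N_S/m.$$

After averaging over $T$, the set $S$ is uniform among all $m$-subsets. The abort probability is thus at most $\alpha+2e^{-m/4}+20c$.

*Rejected outcomes.* Let $Z_S$ be the sum of $V_y^S$ over rejected $y$, and let $B_S=\mathbf 1[N_{T\setminus S}>k/40]$. These operators commute. We bound the contributions of $Z_S(1-B_S)$ and $Z_SB_S$ separately.

By (1),

$$Z_S(1-B_S)\le2Me^{-m/4}+2M\,\mathbf 1[N_S>m/10,\ N_{T\setminus S}\le k/40].$$

The indicator is diagonal in the pattern of excited sites. If it is nonzero for some $S$, the pattern has $N_T\le k/40+m\le k/20$. Hoeffding's inequality without replacement then bounds its average over $S$ by $e^{-m/200}$. Since $\binom kmH_T^{-1}\le1/\alpha$, the first contribution is at most $4Me^{-m/200}/\alpha$.

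For the second, $B_S\le40N_{T\setminus S}/k$ gives

$$\sum_SZ_SB_S\le\frac{40}{k}\sum_{i\in T}Q_iH_{T\setminus i}.\tag{2}$$

Write $H=H_T$ and $H'=H_{T\setminus i}$, so that $H'\le H$ and $H'$ commutes with $Q_i$. Let $X_t=(t+H')^{-1}-(t+H)^{-1}$. From $0\le X_t\le(t+H')^{-1}$ we get

$$X_tH'X_t\le X_t(t+H')X_t\le X_t.$$

Also $\int_0^\infty X_t\,dt=\log H-\log H'$. Hence

$$\begin{aligned}\langle\mathcal T_H(Q_iH')\rangle&=\int_0^\infty\big\|Q_iH'^{1/2}\big((t+H')^{-1}-X_t\big)\varphi\big\|^2dt\\&\le2\langle Q_i\rangle+2\langle\log H-\log H'\rangle.\end{aligned}\tag{3}$$

Average over $k$, $T$ and $i\in T$. The mean of $\langle Q_i\rangle$ is at most $c$. With $\Phi_k=\mathbb E_{|T|=k}\langle\log H_T\rangle$, the mean of the logarithmic difference telescopes:

$$\frac2n(\Phi_n-\Phi_{n/2})\le\frac2n\log\frac{(M+1)\binom nm}{\alpha\binom{n/2}m}\le\frac2n\Big(\log\frac{M+1}\alpha+m\log3\Big).$$

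Combining this with (2) and (3), the total failure probability is at most

$$\alpha+100c+2e^{-m/4}+\frac{4M}\alpha e^{-m/200}+\frac{160}n\Big(\log\frac{M+1}\alpha+m\log3\Big).$$

This is below $10^{-3}$ for sufficiently large $C_0$ and $C_1$. ∎

## 4. Confidence Amplification

Repeating the search would multiply its cost by $\log(1/\delta)$. We instead modify its input so that it almost never aborts, while creating few excitations.

**Proposition 6.** *For each $c\in(0,1)$ there is $\kappa>0$ with the following property. For every effect $W$ on $n$ sites there are an auxiliary space $\mathcal K$ and a linear map $\Gamma:\mathfrak h^{\otimes n}\to\mathfrak h^{\otimes n}\otimes\mathcal K$, independent of $\psi$, such that*

1. *$\Gamma^\dagger W\Gamma\le1$ and $\|\Gamma\|\le n^2$;*
2. *$\|\mathbf 1[N>cn]\,\Gamma\psi^{\otimes n}\|\le e^{-\kappa n}$;*
3. *if $\|1-W\|_c\le1/200$, then $\|W^{1/2}\Gamma\psi^{\otimes n}\|^2\ge1-e^{-\kappa n}$.*

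A polynomial approximation to $W^{-1/2}$, as in oblivious amplitude amplification [17], is the natural first attempt. The difficulty is that it may occasionally create many excitations. We proceed in stages, each of which removes the rare large disturbances of the previous stage and then restores the normalization.

### 4.1 Coherent thinning

Give each site an ancilla consisting of a flag qubit and a spare copy of $\mathfrak h$. Prepare it in the state

$$a=\big(\sqrt{1-\eta}\,|0\rangle+\sqrt\eta\,|1\rangle\big)\otimes|0\rangle,$$

and let $\iota$ be the isometry appending these ancillas. Let $U$ swap each site with its spare if its flag is 1. Let $J$ project onto at most $2\eta n$ flags being 1, and put $N_{\rm anc}=\sum_i(1-|a\rangle\langle a|)_i$.

For a map $G$ on the sites, possibly with an auxiliary output, and an effect $X$ on the sites, define

$$\widehat G=U^\dagger GU\iota,\qquad\overline X=\iota^\dagger U^\dagger XJU\iota.$$

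A *counter* is an operator $\sum_iq_i$, where $q$ is any projector on $\mathfrak h\otimes\mathcal R'$ and $\mathcal R'$ is any spectator space. Write $P_{\le r}$ and $P_{>r}$ for its spectral projectors at the threshold $rn$. The excitation number $N$ is one example.

**Lemma 7.** *Part (a) holds for $r\ge2\eta$, and parts (b) and (c) hold for every counter.*

*(a) $\|1-\overline X\|_{r-2\eta}\le\|1-X\|_r+e^{-\eta n/3}$.*

*(b) $\|P_{>r+\beta}\,\overline X\,P_{\le r}\|\le2e^{-\eta^2\beta^2n/4}$ for $\beta>0$.*

*(c) The map $A=\mathbf 1[N_{\rm anc}\le bn]\,\widehat G$ satisfies $\|P_{>r'}AP_{\le r}\|\le\|G\|\,e^{(b+r-\eta r'/8)n}$. So does $\widehat A$, formed with new ancillas.*

*Proof.* (a) The projector $J$ rejects with probability at most $e^{-\eta n/3}$, by the Chernoff bound. For each flag pattern it accepts, $U$ acts on at most $2\eta n$ sites. Thus $UJ$ raises $N$ by at most $2\eta n$, and the claim follows.

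(b) Let $f_i$ project onto flag $i$ being 1, and let $\Xi=\sum_iq_if_i$. The operator $U\Xi U^\dagger$ acts only on ancillas and spectators, and is diagonal in the flags. Hence $\Xi$ commutes with $U^\dagger XJU$.

Let $\Lambda=\mathbf 1[\Xi\le\eta(r+\beta/2)n]$. Given a counter value $v\le n$, the distribution of $\Xi$ after $\iota$ is binomial with parameters $(v,\eta)$. Hoeffding's inequality bounds both $\|\Lambda\iota P_{>r+\beta}\|$ and $\|(1-\Lambda)\iota P_{\le r}\|$ by $e^{-\eta^2\beta^2n/4}$. Inserting $\Lambda+(1-\Lambda)$ into $\overline X$ gives the claim.

(c) On the range of $P_{\le r}$ we have $\Xi\le rn$, and $U^\dagger GU$ preserves $\Xi$. It therefore suffices to bound

$$P_{>r'}\,\mathbf 1[N_{\rm anc}\le bn]\,\mathbf 1[\Xi\le rn].$$

This operator is block diagonal in the set $I=\{i:q_i=1\}$, with $|I|>r'n$. On each block, its squared norm is at most

$$2^{(b+r)n}\big\|2^{-\Xi/2}\,2^{-N_{\rm anc}}\,2^{-\Xi/2}\big\|.$$

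The last operator factorizes over the ancillas. A factor outside $I$ has norm at most one. A factor in $I$ has norm at most $\frac12+\frac12\langle a|2^{-f}|a\rangle=1-\eta/4$. This proves the bound for $A$.

Conjugating a counter by the new swap gives another counter, with the new ancillas as spectators. The bound for $\widehat A$ follows. ∎

### 4.2 Proof of Proposition 6

**Parameters.** Choose $\kappa>0$ so small that

$$\kappa^{0.01}\le\frac1{144},\qquad\kappa^{0.18}+19\sum_{j\ge0}\kappa^{0.01(10/9)^j}\le c.\tag{4}$$

If $5/n>\kappa$, then $\Gamma=1$ works, since $1/200<e^{-5}$. Otherwise put $u_0=5/n$ and $u_{k+1}=u_k^{0.9}$, and let $K$ be the first index with $u_K>\kappa$. Define

$$\zeta_k=e^{-u_kn},\quad\eta_k=u_k^{0.01},\quad b_k=u_k^{0.2},\quad\beta_k=3u_k^{0.44},\quad\ell_k=\lceil4u_k^{-0.1}\rceil,$$

and $d_k=\sum_{j<k}(4\eta_j+\ell_j\beta_j)$. We have $\ell_k\beta_k\le15u_k^{0.34}$ and $u_{K-1-j}\le\kappa^{(10/9)^j}$. Thus (4) gives $d_K+b_K\le c$.

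**Induction hypothesis.** Let $Y=W^{1/2}$. We construct maps $G_k:\mathfrak h^{\otimes n}\to\mathfrak h^{\otimes n}\otimes\mathcal K_k$ and contractions $\Theta_k$ on the output space. With $W_k=(Y\Theta_kG_k)^\dagger(Y\Theta_kG_k)$, they will satisfy:

- **(I)** $W_k\le1$. Moreover, $\|1-W_k\|_{c-d_k}\le\zeta_k$ whenever $\|1-W\|_c\le1/200$.
- **(II)** $\|G_k\|\le(u_k/u_0)^2$, and $\|P_{>b_k}G_kP_{\le0}\|\le\zeta_k$ for every counter.
- **(III)** $\Theta_k$ raises $N$ by at most $d_kn$.

These hold for $G_0=\Theta_0=1$. For the step from $k<K$ to $k+1$, we drop the index on the parameters and write $\zeta'=\zeta_{k+1}$. Bounds involving $\|\cdot\|_r$ assume $\|1-W\|_c\le1/200$. All other bounds are unconditional.

**Truncation.** Thin at rate $\eta$, and set

$$A=(1+\zeta)^{-1}\mathbf 1[N_{\rm anc}\le bn]\,\widehat{G_k},\qquad\Theta'=\Theta_kUJ.$$

The operator $UN_{\rm anc}U^\dagger$ is a counter that vanishes on the range of $U\iota$. By (II),

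$$\|(1+\zeta)A-\widehat{G_k}\|\le\zeta.$$

The map $Y\Theta'\widehat{G_k}=Y\Theta_kG_kJU\iota$ has Gram operator $\overline{W_k}\le1$. Therefore $X=(Y\Theta'A)^\dagger(Y\Theta'A)$ is an effect.

Since $e^{-\eta n/3}\le\zeta$, Lemma 7(a) shows that every $(c-d_k-2\eta)$-regular $\varphi$ satisfies

$$\|Y\Theta'A\varphi\|\ge\frac{\sqrt{1-2\zeta}-\zeta}{1+\zeta}\ge1-4\zeta.$$

Thus $\|1-X\|_{c-d_k-2\eta}\le8\zeta$.

**Smoothing.** Thin again at rate $\eta$ with new ancillas, and put $\Theta_{k+1}=\Theta'UJ$ using the new $U$ and $J$. The two thinnings raise $N$ by at most $4\eta n$, which gives (III).

The Gram operator of $Y\Theta_{k+1}\widehat A$ is $\overline X$. For $F=1-\overline X$, Lemma 7(a) and (b) give

$$\|F\|_{c-d_k-4\eta}\le9\zeta,\qquad\|P_{>r+\beta}FP_{\le r}\|\le2\zeta'^2.\tag{5}$$

For any counter and any unit vector $\varphi_0$ in the range of $P_{\le r}$, define $\varphi_j=P_{\le r+j\beta}F\varphi_{j-1}$. Since $F$ is a contraction, (5) implies

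$$\|F^j\varphi_0-\varphi_j\|\le2j\zeta'^2.\tag{6}$$

**Normalization.** Let

$$g(z)=\sum_{j<\ell}\binom{2j}j4^{-j}z^j$$

be the Taylor polynomial of $(1-z)^{-1/2}$. The coefficients of the full series decrease from 1. Hence $g\le\ell$ and $1-z^\ell\le\sqrt{1-z}\,g(z)\le1$ on $[0,1]$.

Put $G_{k+1}=\widehat A\,g(F)$. Then $W_{k+1}=(1-F)g(F)^2$, so

$$0\le1-W_{k+1}\le2F^\ell.$$

To check (I), apply (6) to the counter $N$ with $r=c-d_{k+1}$. All of $\varphi_0,\dots,\varphi_\ell$ lie in the subspace covered by the first bound in (5). As $\zeta<1/81$,

$$\|\varphi_\ell\|\le(9\zeta)^\ell\le\zeta^{\ell/2}\le\zeta'^2.$$

It follows that

$$\|1-W_{k+1}\|_{c-d_{k+1}}\le6\ell\zeta'^2.\tag{7}$$

The norm bound in (II) follows from $\ell\le5u^{-0.1}\le(u_{k+1}/u)^2$. For the other bound in (II), apply (6) to an arbitrary counter with $r=0$. The vector $g(F)\varphi_0$ is within $\ell^2\zeta'^2$ of a vector of norm at most $\ell$ in the range of $P_{\le\ell\beta}$. By (4),

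$$b+\ell\beta-\eta b_{k+1}/8\le16u^{0.2}-u^{0.19}/8\le-2u_{k+1}.$$

Lemma 7(c) therefore gives

$$\|P_{>b_{k+1}}G_{k+1}P_{\le0}\|\le\|G_k\|(\ell^2+\ell)\zeta'^2.\tag{8}$$

Let $x=u_{k+1}n\ge25$. Then $\ell\le x$ and $\|G_k\|\le x^2$. The right sides of (7) and (8) are at most $2x^4e^{-x}\zeta'\le\zeta'$, which completes the induction.

**Conclusion.** Take $\Gamma=\Theta_KG_K$. The three claims follow from (I)–(III), because $\zeta_K\le e^{-\kappa n}$, $d_K+b_K\le c$ and $N\psi^{\otimes n}=0$. ∎

### 4.3 Certifying the output

**Corollary 8.** *Fix $c\in(0,1/10]$. There are $C,\kappa'>0$, depending only on $c$, with the following property. Take any finite set of models satisfying the assumptions of Lemma 4, with $s\ge80/\Delta^2$ and $n\ge C\log(2M)$. Let $\Omega_y$ be effects on $n$ sites with $\sum_y\Omega_y\le1$. There is a measurement on $2n$ sites, returning a model or aborting, such that:*

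*(a) for every $\rho$, it returns a model with $L(y)\ge\theta+\Delta$ with probability at most $e^{-\kappa'n}$;*

*(b) if $\|1-\sum_{L(y)\le\theta}\Omega_y\|_c\le10^{-3}$, it aborts with probability at most $e^{-\kappa'n}$.*

*Proof.* Place the tests $V_y$ of Lemma 4 on the second set of $n$ sites. Apply Proposition 6, with constant $c/2$, to $W=\sum_y\Omega_y\otimes V_y$. The effects $\Gamma^\dagger(\Omega_y\otimes V_y)\Gamma$, together with the abort effect $1-\Gamma^\dagger W\Gamma$, form a measurement.

A $(c/2)$-regular vector has at most $cn$ excitations in each half. Under the hypothesis of (b),

$$\|1-W\|_{c/2}\le10^{-3}+e^{-n/4}\le1/200,$$

and (b) follows from Proposition 6.

For (a), the effect $Z=\sum_{L(y)\ge\theta+\Delta}\Omega_y\otimes V_y$ has $\|Z\|_{c/2}\le e^{-n/4}$. Splitting $\Gamma\psi^{\otimes2n}$ at $N=cn$ gives

$$\|Z^{1/2}\Gamma\psi^{\otimes2n}\|\le4n^2e^{-n/8}+e^{-2\kappa n}.$$

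This proves (a) for sufficiently large $C$. ∎

## 5. Selection and Estimation

Both proofs shrink an interval geometrically, a device also used in [8].

### 5.1 Proof of Theorem 1

Fix $\theta$ and $\Delta$, and apply Proposition 5 to the tests of Lemma 4. If $\min L\le\theta$, the resulting measurement finds a model with $L(y)<\theta+\Delta$, with error at most $10^{-3}$ on every $10^{-6}$-regular input.

Now apply Corollary 8 at the threshold $\theta+\Delta$, taking $m=O(\log(M/\delta'))$. The procedure uses $O(\Delta^{-2}\log(M/\delta'))$ copies. Except with probability $\delta'$, it either returns $y$ with $L(y)<\theta+2\Delta$, or aborts and $\min L>\theta$.

Maintain an interval $[a,a+w]$ containing $\min L$, and a model of loss at most $a+w$. Start with $[-1,1]$ and any model. In each round, run the procedure on new copies with $\theta=a+w/3$ and $\Delta=w/6$.

- If it returns a model, keep that model and the lower two thirds of the interval.
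- If it aborts, keep the old model and the upper two thirds.

Stop when $w\le\varepsilon$. Give the $i$-th round from the end the failure probability $2^{-i}\delta$. Its width is at least $(3/2)^{i-1}\varepsilon$, so the total number of copies is

$$O\Big(\varepsilon^{-2}\sum_{i\ge1}(4/9)^i\big(\log(M/\delta)+i\big)\Big)=O\big(\varepsilon^{-2}\log(M/\delta)\big).\qquad∎$$

### 5.2 Proof of Theorem 2

The guarantees in [8, 9] concern product inputs, whereas Corollary 8 requires regular ones. The next lemma extends their minimax approach accordingly.

**Lemma 9.** *There is an absolute $c\in(0,1/2)$ with the following property. For any effects $E_1,\dots,E_M$ on a site, there is a measurement on $k=O(\log M)$ sites returning bits $z_1,\dots,z_M$. Whenever $\langle E_j\rangle_\psi$ is within $10^{-4}$ of a bit $b$, we have $\Pr[z_j\ne b]\le2^{-8}$ on every $c$-regular input.*

*Proof.* Write $\nu=(j,b)$, with $E_\nu=E_j$ if $b=1$ and $E_\nu=1-E_j$ otherwise. By the minimax theorem [18], it suffices to bound the average error for each finitely supported prior $\pi$ on admissible triples $(\nu,\psi,\varphi)$, where $\varphi$ is the input.

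Decompose $\varphi=\sum_{|S|\le ck}\varphi_S$ according to the set of excited sites. For $h=(\nu,\psi,\varphi,S)$, put

$$\omega_h=\pi(\nu,\psi,\varphi)\operatorname{tr}_{\mathcal R}|\varphi_S\rangle\langle\varphi_S|,\qquad\sigma=\sum_h\omega_h.$$

Then $\sigma$ is a state. Let $p_\nu$ be the probability of $\nu$, and $\tau_\nu$ the average reduced input given $\nu$. There are at most $e^{kh_2(c)}$ sets $S$, where $h_2$ is the binary entropy. Cauchy–Schwarz gives $p_\nu\tau_\nu\le e^{kh_2(c)}\sigma$. For the relative entropy $D(A\|B)=\operatorname{tr}A(\log A-\log B)$, this implies

$$\sum_\nu p_\nu D(\tau_\nu\|\sigma)\le\log(2M)+kh_2(c).\tag{9}$$

Take $k$ even. Draw a size uniformly from $\{0,\dots,k/2-1\}$, and a uniform set $T$ of that size. Superscripts denote marginals. On the support of $\sigma^T$, measure $h$ with the effects $\mathcal T_{\sigma^T}(\omega_h^T)$, and complete the measurement arbitrarily elsewhere. Output $z_j=1$ with probability $\langle E_j\rangle_{\psi_h}$.

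Fix $\nu$, write $\tau=\tau_\nu$, and draw $i\notin T$ uniformly. Measuring $\{1-E_\nu,E_\nu\}$ on site $i$ splits the marginals as $\tau^T=\tau_0+\tau_1$ and $\sigma^T=\sigma_0+\sigma_1$. For $\lambda>0$,

$$\begin{aligned}D(\tau^{T\cup i}\|\sigma^{T\cup i})&\ge D(\tau_0\|\sigma_0)+D(\tau_1\|(1+\lambda)\sigma_1)+\log(1+\lambda)\operatorname{tr}\tau_1\\&\ge D(\tau^T\|\sigma^T+\lambda\sigma_1)+\log(1+\lambda)\operatorname{tr}\tau_1\\&\ge D(\tau^T\|\sigma^T)-\lambda\operatorname{tr}[\tau^T\mathcal T_{\sigma^T}(\sigma_1)]+\log(1+\lambda)\operatorname{tr}\tau_1.\end{aligned}$$

The first two steps use data processing, and the third uses operator concavity of the logarithm. We now average over $T$ and $i$, using three facts.

- The relative entropy increments telescope, so their mean is at most $(2/k)D(\tau\|\sigma)$.
- By (1), the mean of $\operatorname{tr}\tau_1$ is at least $1-2\cdot10^{-4}-2c$.
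- We have $\sigma_1\le\sum_h\omega_h^T\big(\langle E_\nu\rangle_{\psi_h}+\mathbf 1[i\in S_h]\big)$. For fixed $T$ and $h$, the indicator has mean at most $2c$.

Together with (9), these bound the average success probability below by

$$\frac{\log(1+\lambda)}\lambda\big(1-2\cdot10^{-4}-2c\big)-2c-\frac2\lambda\Big(\frac{\log(2M)}k+h_2(c)\Big).$$

Take $\lambda=10^{-3}$, then $c$ small and $k/\log(2M)$ large. The bound then exceeds $1-2^{-8}$. ∎

To prove Theorem 2, maintain an interval of width $w$ and midpoint $a_j$ for each $\mu_j=\operatorname{tr}(O_j\rho)$. Set $\Delta=w/12$ and $s=\lceil80/\Delta^2\rceil$. Let $E_j$ project onto the site mean of $O_j$ exceeding $a_j$. Treat each $z\in\{0,1\}^M$ as a model with loss

$$L(z)=\max_j(-1)^{z_j}(\mu_j-a_j).$$

Apply Lemma 9 to $r\ge\log(10^3M)$ blocks of $k$ sites and take coordinatewise majorities. On a $(c/10)$-regular input, at most $r/10$ blocks have more than $ck$ excitations.

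Use Lemma 3, with $P$ the projector onto the regular subspace of a block and $E$ the effect of a wrong bit. Each $j$ with $|\mu_j-a_j|\ge\Delta$ then receives the wrong majority with probability at most $e^{-r}$. Hence $L(z)\le\Delta$ except with probability $10^{-3}$.

Increase $r$ if necessary and apply Corollary 8 with $\theta=\Delta$. Using $O(\log^2M+\log(1/\delta'))$ sites, we obtain $z$ with $L(z)<w/6$, except with probability $\delta'$. Keep the upper two thirds of interval $j$ if $z_j=1$, and the lower two thirds otherwise. Summing over rounds as in Section 5.1 proves the theorem. ∎

## 6. High Energy Physics Applications

### 6.1 Event classification with variational circuits

Suppose each training event has a signal or background label $l=\pm1$ and a single copy of a quantum state. Let $U_\vartheta$ be a circuit with arbitrary fixed gates and $p$ Pauli rotations $e^{-i\vartheta_kP_k/2}$, followed by a $Z$ measurement. Its misclassification probability is $\operatorname{tr}(O_\vartheta\rho)$, where

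$$O_\vartheta=\sum_l|l\rangle\langle l|\otimes\tfrac12\big(1-l\,U_\vartheta^\dagger ZU_\vartheta\big).$$

Since $\|\partial O_\vartheta/\partial\vartheta_k\|\le1/2$, restricting the angles to a grid of spacing $\varepsilon/p$ changes the minimum by at most $\varepsilon/2$. Theorem 1 at accuracy $\varepsilon/2$ finds parameters within $\varepsilon$ of the globally optimal error using

$$O\big(\varepsilon^{-2}(p\log(p/\varepsilon)+\log(1/\delta))\big)$$

events. This count is independent of the number of qubits.

### 6.2 Choosing a quantum simulation

Let $\sigma_1,\dots,\sigma_M$ be known, possibly mixed states, such as the outputs of a simulation at $M$ values of its couplings. Write $d_{\rm tr}$ for trace distance and let $\mathrm{opt}=\min_yd_{\rm tr}(\rho,\sigma_y)$, attained at $y_*$.

We use the reduction of Yatracos [19], as in [5]. Let $A_{ab}$ project onto the positive part of $\sigma_a-\sigma_b$, and set

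$$L(y)=\max_{a,b}|\operatorname{tr}A_{ab}(\rho-\sigma_y)|.$$

This loss involves at most $2M^3$ operators of norm at most one. It satisfies $L(y_*)\le\mathrm{opt}$ and $d_{\rm tr}(\sigma_y,\sigma_{y_*})\le L(y)+L(y_*)$. From $O(\varepsilon^{-2}\log(M/\delta))$ events, Theorem 1 therefore returns, with probability at least $1-\delta$, a simulation with

$$d_{\rm tr}(\rho,\sigma_y)\le3\,\mathrm{opt}+\varepsilon.$$

### 6.3 Gradients

The cost of the shift rule described in [1] grows linearly with the number $p$ of parameters. Each derivative is the expectation of a known bounded operator, so shadow tomography applies [20]. Theorem 2 estimates all derivatives within $\varepsilon$ from $O(\varepsilon^{-2}(\log^2p+\log(1/\delta)))$ events. Theorem 1 finds a coordinate whose slope is within $\varepsilon$ of the steepest from $O(\varepsilon^{-2}\log(p/\delta))$ events.

## 7. Discussion and Outlook

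### 7.1 Limitations

**Quantum memory.** Joint processing of events is necessary. Distinguishing the maximally mixed state on $q$ qubits from $(1+\varepsilon P)/2^q$, for an unknown signed Pauli string $P$, takes $\Omega(2^q/\varepsilon^2)$ events if they are measured one at a time [21]. Theorem 1, followed by a direct check of the selected string, needs $O((q+\log(1/\delta))/\varepsilon^2)$.

**Running time.** The theorems count events only. The measurements may need very large circuits, and the constants in Section 4 are far too large for practical use.

**Shadow tomography at constant confidence.** Theorem 2 does not improve on [8, 9] when $\delta$ is constant or polynomially small in $M$. Whether its $\log^2M$ term can be reduced to $\log M$ remains open.

### 7.2 Concluding remarks

Choosing a classifier or a simulation from quantum events takes, in the worst case, the same number of events as the classical problem up to a constant factor. This holds at every accuracy, confidence level and dimension. The remaining question for these tasks is whether efficient circuits can attain the same rate.
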